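\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\x{\mathbf x}\def\M{\mathbf M}\def\E{\mathbf E}\def\PP{\mathbf P}
\def\one{\mathbf 1}\def\LL{\mathcal L}\def\BB{\mathcal B}
\def\p{\mathfrak p}\def\q{\mathfrak q}

\begin{document}

\begin{center}
\Large\bf On the largest prime factor of the values\\ of cyclotomic forms and of norm forms
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Let $F$ be an irreducible binary form of even degree $d\ge4$, for instance a cyclotomic form. We show that many of the values $F(x,y)$ with $|x|,|y|\le B$ have a prime factor larger than $B^{2+1/(\log\log B)^{37}}$. The same holds, with $r$ in place of $2$, for incomplete norm forms in $r$ variables whose degree is a multiple of $r$. The proof carries out Chebyshev's argument under a weight built from the Erd\H os--Hooley function. It is unconditional and effective.

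\section{Introduction}

The cyclotomic form $\Phi_n(X,Y)$ is irreducible of degree $\varphi(n)$, and this degree is even for $n\ge3$. Fouvry and Waldschmidt \cite{FW}, building on Stewart and Xiao \cite{SX}, counted the integers represented by the cyclotomic forms of degree at least $d\geq 4$. Much less is known about the factorization of these integers. None of these forms is known to represent infinitely many primes, and the classical substitute is to look for large prime factors.

The letter $p$ always denotes a prime, and $P(m)$ is the largest prime factor of $m$. For an irreducible binary form $F$ of degree $d\ge3$, put
$$
P_F(B)=\max\bigl\{P(F(x,y)):\ 0<\max(|x|,|y|)\le B\bigr\}.
$$
These values of $F$ have level of distribution $B^2$, by work of Greaves \cite{Gr} refined by Daniel \cite{Da}. Chebyshev's argument then yields
\begin{equation}\label{cheb}
P_F(B)\gg B^2\log B .
\end{equation}
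Cubic forms represent primes \cite{HM}, subject to local conditions. For even $d\ge 4$ we know of no improvement of \eqref{cheb} in the literature.

The analogous problem for $f(1),\dots,f(x)$, where $f$ is a nonlinear irreducible polynomial in one variable, has a long history. Following Erd\H os \cite{Er} and Erd\H os and Schinzel \cite{ES}, Tenenbaum \cite{Te90} found a prime factor exceeding
\begin{equation}\label{ten}
x\exp\bigl((\log x)^{a}\bigr)\qquad(a<2-\log4=0.61\dots).
\end{equation}
A bound $x^{1+c}$ was obtained in small degree by Hooley \cite{Ho67}, Heath-Brown \cite{HB}, Dartyge and Maynard \cite{DM} and Ermoshin \cite{Em}, among others. Very recently Hu and Lee obtained it in every degree (see \cite{Lee}). For a binary form, fixing one variable gives only $B^{1+c}$. The method of Hooley and Heath-Brown counts values divisible by moduli that exceed the level of distribution by a power, and we know of no such count for a general binary form.

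Our main result uses no modulus beyond that level.

\begin{thm}\label{thmbin}
Let $F\in\Z[X,Y]$ be an irreducible form of even degree $d\ge4$, and let $\kappa>\log4-1=0.386\dots$ For all sufficiently large $B$, at least $B^2/(\log B)^{\kappa}$ nonzero pairs $(x,y)\in\Z^2$ with $|x|,|y|\le B$ satisfy
$$
P(F(x,y))>B^{2+1/(\log\log B)^{37}}.
$$
\end{thm}

By Thue's lemma, every nonzero class modulo $p$ is a quotient of two integers of absolute value at most $\sqrt p$. For roots of unity this can be improved infinitely often.

\begin{cor}\label{corcyc}
Suppose that $\varphi(n)\ge4$. For infinitely many primes $p$, there is an element of order $n$ in $\F_p^\times$ of the form $x/y$ with
$$
|x|,\,|y|\le p^{\frac12-\frac1{5(\log\log p)^{37}}}.
$$
\end{cor}

\begin{rem}
The natural goal is $P_F(B)>B^{2+c}$ with a fixed $c>0$, and we do not reach it. The factor that we gain over $B^2$ is $\exp(\log B/(\log\log B)^{37})$. It should be compared with the factors gained in \eqref{cheb} and \eqref{ten}. We have not optimized the exponent $37$.
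\end{rem}

Theorem \ref{thmbin} is the case $r=2$ of a result on norm forms. Let $K$ be a number field of degree $d$. Let $\alpha_1,\dots,\alpha_r$ be integers of $K$, linearly independent over $\Q$, such that the quotients $\alpha_i/\alpha_1$ generate $K$. Put
\begin{equation}\label{defF}
\ell(\x)=\alpha_1x_1+\dots+\alpha_rx_r,\qquad F(\x)=N_{K/\Q}\,\ell(\x),\qquad |\x|=\max_i|x_i|.
\end{equation}
Here the level of distribution is $B^r$. Maynard \cite{Ma} found prime values of such forms, built on a power basis, when $r\ge 3d/4$. Our forms have $r\le d/2$, and $d$ may be arbitrarily large.

\begin{thm}\label{thmnorm}
Let $F$ be as in \eqref{defF}, with $r\ge2$ and $d=(k+1)r$ for some integer $k\ge1$. Let $\kappa>\log4-1$. For all sufficiently large $B$, at least $B^r/(\log B)^\kappa$ points $\x\in\Z^r$ with $0<|\x|\le B$ satisfy
$$
P(F(\x))>B^{r+1/(\log\log B)^{37}}.
$$
\end{thm}

\begin{rem}
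When $r$ divides $d$, Chebyshev's argument is compatible with the following scenario, in which $X=B^r$: nearly every value is the product of an integer close to $X$ and of $k$ primes slightly larger than $X$. This is what has to be excluded.

Erd\H os, Schinzel and Tenenbaum exploit the fact that a value with a divisor in $(X/2,X]$ cannot have this shape. Such values are rare, and their gain is limited by the density of these values. We start from the same divisors, but we weight each value by the concentration of its small divisors, so that the rare values carry much of the mass. The weight is then cut at a point adapted to the $k$-th largest prime factor of the value. The lower part is independent of the large primes, and a moment estimate controls the upper part.
\end{rem}

The elementary facts on norm forms are in \S\ref{secforms}, and two estimates for the concentration of divisors are in \S\ref{secdelta}. The theorems are proved in \S\ref{secproof} and \S\ref{secend}.

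\section{Some properties of norm forms}\label{secforms}

Until the end of \S\ref{secproof}, the form $F$ is as in Theorem \ref{thmnorm} and $B$ is large. Implied constants may depend on the $\alpha_i$ and on $\kappa$. We put
$$
X=B^r,\qquad \LL=\log X,\qquad L=\log\LL,\qquad \BB=\{\x\in\Z^r:0<|\x|\le B\}.
$$
For a function $f$ on $\BB$ we write
$$
\M f=(2B)^{-r}\sum_{\x\in\BB}f(\x).
$$
There is a constant $c_0\ge1$ such that
\begin{equation}\label{size}
1\le|F(\x)|\le c_0X^{k+1}\le B^{d+1}\qquad(\x\in\BB).
\end{equation}
As usual, $\omega(m)$ counts the distinct prime factors of $m$, and $v_p$ is the $p$-adic valuation.

\subsection{Local densities}
For a nonzero ideal $\mathfrak a$ of $\mathcal O_K$, let
$$
\Lambda(\mathfrak a)=\{\x\in\Z^r:\ell(\x)\in\mathfrak a\},\qquad i(\mathfrak a)=[\Z^r:\Lambda(\mathfrak a)]\le N\mathfrak a .
$$
The $d$ conjugates of the linear form $\ell/\alpha_1$ are distinct. Fix $p_0\ge2d$ such that every $p>p_0$ is unramified in $K$ and prime to $\alpha_1$, and such that these conjugates remain distinct modulo each prime above $p$ in the Galois closure.

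\begin{lem}\label{lemlocal}
Let $\p$ be a prime ideal above $p>p_0$.
\begin{enumerate}
\item We have $i(\p^j)\ge p^j$ for $j\ge1$, with equality if $\p$ has degree one.
\item If $\p$ has degree at least two, then $i(\p)\ge p^2$.
\item Distinct primes of degree one above $p$ define distinct hyperplanes of $\F_p^r$.
\end{enumerate}
\end{lem}

\begin{proof}
The index $i(\p^j)$ is the order of the subgroup of $\mathcal O_K/\p^j$ generated by the $\alpha_i$, and $\alpha_1$ has additive order $p^j$. This gives (1). The images of $\ell/\alpha_1$ under the $d$ homomorphisms $\mathcal O_K\to\overline{\F}_p$ are distinct and have first coefficient $1$. This gives (3). If $i(\p)=p$, all the $\alpha_i/\alpha_1$ reduce to elements of $\F_p$. Then only one of these homomorphisms can have kernel $\p$, which gives (2).
\end{proof}

For $p>p_0$, let $\varrho(p)$ be the number of primes of degree one above $p$, and let $\sigma_p(\x)$ be the number of those which divide $\ell(\x)$. For $p\le p_0$ put $\varrho(p)=\sigma_p=0$. For squarefree $m$ put
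$$
\varrho(m)=\prod_{p\mid m}\varrho(p),\qquad \sigma(m)=\prod_{p\mid m}\sigma_p .
$$
Landau's prime ideal theorem gives
\begin{equation}\label{pit}
\sum_{p\le t}\varrho(p)=\operatorname{li}(t)+O\bigl(t/(\log t)^3\bigr).
\end{equation}
Hence, for some constant $c_1$,
\begin{equation}\label{mertens}
\sum_{p\le t}\frac{\varrho(p)\log p}{p}=\log t+O(1),\qquad
\sum_{p\le t}\frac{\varrho(p)}p=\log\log t+c_1+O\Bigl(\frac1{\log t}\Bigr).
\end{equation}

The number $\sigma_p(\x)$ depends only on $\x$ modulo $p$. We write $\PP$ and $\E$ for probability and expectation when these residue classes are uniform and independent for the various $p$. By Lemma \ref{lemlocal},
\begin{equation}\label{model}
\E\,\sigma_p=\varrho(p)/p,\qquad \PP(\sigma_p\ge2)\le d^2/p^2 .
\end{equation}
Therefore every fixed $f:\{0,\dots,d\}\to[0,\infty)$ with $f(0)=1$ satisfies
\begin{equation}\label{euler}
\E\prod_{y<p\le z}f(\sigma_p)\ll\Bigl(\frac{\log z}{\log y}\Bigr)^{f(1)-1}\qquad(2\le y\le z).
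\end{equation}

\subsection{Counting lattice points}
Let $\Lambda\subset\Z^r$ be a lattice of rank $r$ whose shortest nonzero vector has norm $\lambda$. Counting in a reduced basis shows that any translate of $\Lambda$ has
\begin{equation}\label{lattice}
\frac{(2B)^r}{\det\Lambda}+O\bigl(1+(B/\lambda)^{r-1}\bigr)
\end{equation}
points in $[-B,B]^r$. When $\Lambda=\Lambda(\mathfrak a)$, we denote $1+(B/\lambda)^{r-1}$ by $\operatorname{err}(\mathfrak a)$. These errors are summed as in \cite{Da}.

\begin{lem}\label{lemerr}
Consider a family of at most $D$ ideals $\q$, such that each $\x\in\BB$ lies in at most $M$ of the lattices $\Lambda(\q)$, where $D,M\ge1$. Then
$$
\sum_\q \operatorname{err}(\q)\ll D+MB^{r-1}D^{1/r}.
$$
\end{lem}

\begin{proof}
Let $T=\min(B,D^{1/r})$. The lattices with $\lambda>T$ contribute at most $D(B/T)^{r-1}\le D+B^{r-1}D^{1/r}$ to $\sum(B/\lambda)^{r-1}$. The others contribute at most
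$$
M\sum_{0<|\x|\le T}(B/|\x|)^{r-1}\ll MB^{r-1}T.\qedhere
$$
\end{proof}

\subsection{Exceptional values}

\begin{lem}\label{lemexc}
For fixed $C\ge1$, we have $\M\,C^{\omega(F)}\ll\LL^{dC^{d+1}}$. Moreover, uniformly for $Y\ge1$ and for prime powers $p^j$,
$$
\M\,\one_{|F|<B^d/Y}\ll Y^{-1/d}+B^{-1},\qquad \M\,\one_{p^j\mid F}\ll p^{-j/d}+B^{-1}.
$$
\end{lem}

\begin{proof}
For fixed $x_2,\dots,x_r$, the form $F$ is a polynomial of degree $d$ in $x_1$, with leading coefficient $N\alpha_1\ne0$. If $|F|<B^d/Y$, then $x_1$ is within $O(BY^{-1/d})$ of one of its complex roots. If $p^j\mid F$, then $x_1$ is within $p$-adic distance $O(p^{-j/d})$ of one of its roots in $\overline{\Q}_p$. This proves the last two bounds.

For the first one, let $q$ be the product of the $\lfloor\omega(F(\x))/(d+1)\rfloor$ smallest prime factors of $F(\x)$. By \eqref{size} we have $q\le B$, and $\omega(F(\x))\le(d+1)(\omega(q)+1)$. A given squarefree $q\le B$ divides $F(\x)$ for $O(Xd^{\omega(q)}/q)$ points of $\BB$. Hence
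$$
\M\, C^{\omega(F)}\ll\prod_{p\le B}\bigl(1+dC^{d+1}/p\bigr).\qedhere
$$
\end{proof}

\subsection{Independence of the small primes}
Let $A=2(d+1)^2$. For $z\le X$, let $\nu_z$ be the number of $p\le z$ with $\sigma_p\ne0$. A \emph{weight of order $z$} is a function $w$ of $(\sigma_p)_{p\le z}$ such that
$$
0\le w\le A^{1+\nu_z}.
$$
It is both a function on $\BB$ and a random variable. By Lemma \ref{lemexc} and \eqref{euler}, we can fix $C_0\geq 1$ so that $J=\lceil C_0L\rceil$ satisfies
\begin{equation}\label{defJ}
2^{-J}\,\M(5A)^{\omega(F)}+2^{-J}\,\E(5A)^{\nu_X}\ll\LL^{-10}.
\end{equation}
In particular, every weight satisfies
\begin{equation}\label{manyprimes}
\M(w\one_{\omega(F)>J})\ll\LL^{-10}.
\end{equation}
We put
$$
z(\theta)=X^{\theta/(4drJ)} .
$$

\begin{prop}\label{propind}
Let $\LL^{-1+1/(6r)}\le\theta\le1$, and let $w$ be a weight of order $z=z(\theta)$. Then
\begin{equation}\label{ind1}
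\M w=\E w+O(\LL^{-9}).
\end{equation}
Next, let $\q$ run over the powers $\p^j$, of norm at most $B^{d+1}$, of the prime ideals above the primes $z<p\le X^{1-\theta}$. Let $0\le c(\p^j)\le\log N\p$, and put $g=\sum_\q c(\q)\one_{\Lambda(\q)}$. Then
\begin{equation}\label{ind2}
\M(wg)=\E w\sum_\q\frac{c(\q)}{i(\q)}+O(\LL^{-9}).
\end{equation}
Both estimates are uniform in $\theta$, $w$ and $c$.
\end{prop}

\begin{proof}
For squarefree $q$ composed of primes at most $z$, put
$$
\phi_q=\sum_{m\mid q}\mu(q/m)\,w_m,
$$
where $w_m$ is the value of $w$ after replacing $\sigma_p$ by $0$ for all $p\nmid m$. Then $w=\sum_q\phi_q$. The function $\phi_q$ depends only on $\x$ modulo $q$, vanishes when $\sigma(q)=0$, and is bounded by $A(2A)^{\omega(q)}$. Let $w^\sharp$ be the sum of the $\phi_q$ with $\omega(q)\le J$. We have
$$
|w-w^\sharp|\le A\sum_{j>J}\binom{\nu_z}j(2A)^j\le A\,2^{-J}(5A)^{\nu_z}.
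$$
Also $0\le g\le\log|F|\ll\LL$ on $\BB$, and $\sum c(\q)/i(\q)\ll\LL$ by Lemma \ref{lemlocal}. By \eqref{defJ}, it suffices to prove both formulas for $w^\sharp$.

The moduli $q$ in $w^\sharp$ are at most $z^J$. In all they have at most $z^{J(r+1)}\le X^{\theta/(2r)}$ residue classes of vectors, and $(2A)^J=\LL^{O(1)}$. Apply \eqref{lattice} to each class. This gives \eqref{ind1} for $w^\sharp$, with an error $\ll\LL^{O(1)}X^{1/(2r)}/B$.

The intersection of a class modulo $q$ with $\Lambda(\q)$ is a translate of $q\Lambda(\q)$. So the error in \eqref{ind2} for $w^\sharp$ is
$$
\ll\LL^{O(1)}X^{\theta/(2r)-1}\sum_\q\operatorname{err}(\q).
$$
Lemma \ref{lemerr} applies with $D\ll\LL X^{1-\theta}$ and $M\ll\LL$. The error is therefore $\ll\LL^{O(1)}X^{-\theta/(2r)}$, which is negligible because $\theta\LL\ge\LL^{1/(6r)}$.
\end{proof}

\section{Concentration of divisors}\label{secdelta}

The Erd\H os--Hooley function \cite{Ho79} is
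$$
\Delta(n)=\sup_{t>0}\#\{m\mid n:\ t<m\le et\}.
$$
It satisfies $\Delta(ab)\le\tau(a)\Delta(b)$, where $\tau$ is the divisor function. We use the following theorem of Koukoulopoulos and Tao \cite{KT}.

\begin{thm}\label{thmKT}
For $t\ge100$, we have $\sum_{n\le t}\Delta(n)\ll t(\log\log t)^{11/4}$.
\end{thm}

For $e\le y\le z$ define
$$
\Delta_{y,z}=\sup_{t>0}\ \sum_{t<m\le yt}\sigma(m),
$$
where $m$ runs over the squarefree integers composed of primes in $(y,z]$, including $m=1$. We abbreviate $\Delta_{e,z}$ to $\Delta_z$. Note that $1\le\Delta_{y,z}\le\prod_{y<p\le z}(1+\sigma_p)$. Let $a_z$ be the product of the $p\le z$ with $\sigma_p\ne0$, and put
$$
W_z=\Delta_z\Bigl(2+\frac{\log a_z}{\log z}\Bigr)\le(2+\nu_z)\Delta_z .
$$
For $e\le z\le z'$ we have
\begin{equation}\label{split}
\Delta_{z'}\le W_z\,\Delta_{z,z'} .
\end{equation}
Indeed, write an integer $m\in(t,et]$ with $\sigma(m)\neq 0$ as $m'm''$, where $m'\mid a_z$ and $m''$ is composed of primes in $(z,z']$. For fixed $m''$, the sum over $m'$ is at most $\Delta_z$. The integer $m''$ lies in $(t/a_z,et]$, which is covered by at most $2+\log a_z/\log z$ intervals $(u,zu]$.

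\subsection{The mean value}

\begin{prop}\label{propmean}
For large $z$, we have $2\le\E W_z\ll(\log\log z)^{11/4}$.
\end{prop}

\begin{proof}
Let $\Delta_z^{(p)}$ be the value of $\Delta_z$ after replacing $\sigma_p$ by $0$. It is independent of $\sigma_p$, and $\Delta_z^{(p)}\le\Delta_z\le(1+\sigma_p)\Delta_z^{(p)}$. Hence
$$
\E(\Delta_z\one_{\sigma_p\ne0})\le\frac{2\varrho(p)}p\,\E\Delta_z .
$$
By \eqref{mertens}, this gives $\E W_z\ll\E\Delta_z$.

We have $\Delta_z\le\sigma(a_z)\Delta(a_z)$ and $\PP(\sigma_p=0)\ge1-d/p$. So \eqref{model} and \eqref{euler} give
\begin{equation}\label{sumideal}
\E\Delta_z\ll\frac1{\log z}\sum_{a}\Delta(a)\prod_{p\mid a}\frac{\varrho(p)}{p-d},
\end{equation}
where $a$ is squarefree and composed of primes in $(p_0,z]$.

To remove $\varrho$, we match prime ideals with rational primes. Let $q_1\le q_2\le\cdots$ list each prime $p$ exactly $\varrho(p)$ times, and let $p_1<p_2<\cdots$ be all the primes. By \eqref{pit} and the prime number theorem, there is a constant $C$ such that
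$$
\Bigl|\log\frac{q_i}{p_i}\Bigr|\le\epsilon_i,\qquad \frac1{q_i-d}\le\frac{e^{\epsilon_i}}{p_i},\qquad\text{where }\epsilon_i=\frac C{(\log p_i)^2}.
$$
Each $a$ equals $\prod_{i\in I}q_i$ for exactly $\varrho(a)$ sets $I$. To such a set attach $n=\prod_{i\in I}p_i$ and $\epsilon(n)=\sum_{i\in I}\epsilon_i$. Then $P(n)\le z^2$. The logarithms of corresponding divisors of $a$ and $n$ differ by at most $\epsilon(n)$, so
$$
\Delta(a)\le(2+2\epsilon(n))\Delta(n)\le2e^{\epsilon(n)}\Delta(n).
$$
Expand $e^{2\epsilon(n)}=\sum_{b\mid n}\prod_{p_i\mid b}(e^{2\epsilon_i}-1)$, and use $\Delta(bm)\le\tau(b)\Delta(m)$. The sum in \eqref{sumideal} is then at most
$$
2S\prod_i\Bigl(1+\frac{2(e^{2\epsilon_i}-1)}{p_i}\Bigr)\ll S,\qquad\text{where } S=\sum_{P(m)\le z^2}\frac{\mu^2(m)\Delta(m)}m .
$$
Finally,
$$
\sum_{P(m)\le z^2}\frac{\mu^2(m)\Delta(m)}m\log m\le S\sum_{p\le z^2}\frac{2\log p}p\le5S\log z .
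$$
So the integers $m\le z^{10}$ contribute at least half of $S$. Theorem \ref{thmKT} and partial summation give $S\ll\log z\,(\log\log z)^{11/4}$.
\end{proof}

\subsection{Moments}
The next estimate adapts Tenenbaum's induction on the moments of $\Delta$ \cite{Te85,Te90}. We need a bound that depends only on the ratio $\log z/\log y$, so we give the proof.

\begin{prop}\label{propmom}
Let $1\le q\le2$ and $\varepsilon>0$. Uniformly for $e\le y\le z$, we have
$$
\E\,\Delta_{y,z}^q\ll_{q,\varepsilon}\Bigl(\frac{\log z}{\log y}\Bigr)^{2^q-q-1+\varepsilon}.
$$
\end{prop}

\begin{proof}
Choose an integer $h\ge3$ such that $\gamma=q/h\le\varepsilon/3$. Put $H=\log y\ge1$ and $\beta=2^q-q-1\ge0$. For $v\ge y$ let
$$
f_v(t)=\sum_{t<(\log m)/H\le t+1}\sigma(m),\qquad I_j(v)=\int_{\mathbb R}f_v(t)^j\,dt,\qquad U(v)=\E\,I_h(v)^\gamma,
$$
where $m$ is squarefree and composed of primes in $(y,v]$. Thus $I_1(v)=\prod_{y<p\le v}(1+\sigma_p)$.

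One of the two halves of an extremal interval carries a mass at least $\Delta_{y,v}/2$. Hence $f_v\ge\Delta_{y,v}/2$ on a set of measure $1/2$, and $\E\Delta_{y,v}^q\ll U(v)$. It therefore suffices to prove that
\begin{equation}\label{goalU}
U(v)\ll\xi^{\beta+3\gamma},\qquad\text{where }\xi=\frac{\log v}{H}.
\end{equation}

Let $\delta>0$ be a small constant. Put $\log v'=e^\delta\log v$ and $N=\sum_{v<p\le v'}\sigma_p$. The variable $N$ is independent of $f_v$. If $v\ge v_0(\delta)$, then \eqref{mertens} and \eqref{model} give
$$
\E N=\delta+O(\delta^2)\le1,\qquad \E\,4^N=1+3\delta+O(\delta^2),
$$
with absolute implied constants. Since $4^N\one_{N\ge2}\le2(4^N-1-3N)$, we deduce that $\E(4^N\one_{N\ge2})=O(\delta^2)$.

We compare $I_h(v')$ with $I_h(v)$. Taking a new prime $p$ into account replaces $f(t)$ by $f(t)+\sigma_pf(t-t_p)$, where $t_p=(\log p)/H$.

\noindent$\bullet$ If $N=0$, nothing changes.

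\noindent$\bullet$ If $N\ge2$, Minkowski's inequality gives $I_h(v')^\gamma\le4^NI_h(v)^\gamma$.

\noindent$\bullet$ If $N=1$ and $\sigma_p=1$, then $I_h(v')^\gamma\le2^\gamma I_h(v)^\gamma+G_p^\gamma$, where
$$
G_p=\sum_{0<j<h}\binom hj\int f_v(t)^{h-j}f_v(t-t_p)^j\,dt .
$$
Using $2^\gamma-1\le\gamma$, and H\"older's inequality in the sum over $p$, we obtain
\begin{equation}\label{rec}
U(v')\le\bigl(1+\gamma\delta+O(\delta^2)\bigr)U(v)+\E\Bigl(\sum_{v<p\le v'}\frac{\varrho(p)}pG_p\Bigr)^\gamma .
\end{equation}

Let $\tilde f(s)=f_v(s-1)+f_v(s)+f_v(s+1)$. Then $f_v(t)^j\le\int_t^{t+1}\tilde f(s)^j\,ds$. By \eqref{mertens}, the sum of $\varrho(p)/p$ over the $p>v$ with $t_p$ in a given interval of length $1$ is $O(1/\xi)$. It follows that, uniformly in $t$,
$$
\sum_{p>v}\frac{\varrho(p)}pf_v(t-t_p)^j\ll_h\frac{I_j(v)}\xi .
$$
H\"older's inequality gives $I_jI_{h-j}\le I_1^{h/(h-1)}I_h^{(h-2)/(h-1)}$ for $0<j<h$. Therefore
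$$
\Bigl(\sum_{v<p\le v'}\frac{\varrho(p)}pG_p\Bigr)^\gamma\ll_h\bigl(\xi^{\gamma-q}I_1(v)^q\bigr)^{\frac1{h-1}}\bigl(I_h(v)^\gamma\bigr)^{\frac{h-2}{h-1}} .
$$
By Young's inequality, the left side is at most
$$
\delta^2I_h(v)^\gamma+O_{h,\delta}\bigl(\xi^{\gamma-q}I_1(v)^q\bigr).
$$
Also $\E I_1(v)^q\ll\xi^{2^q-1}$ by \eqref{euler}. We now fix $\delta$ small enough in terms of $\gamma$. Then \eqref{rec} becomes
$$
U(v')\le e^{2\gamma\delta}U(v)+O(\xi^{\beta+\gamma}).
$$
The passage from $v$ to $v'$ multiplies $\xi^{\beta+3\gamma}$ by at least $e^{3\gamma\delta}$. At $v=\max(y,v_0)$ we have $U(v)\ll1$. So \eqref{goalU} follows by induction along the sequence $v,v',v'',\dots$ starting at this point. It then holds for all $v\ge y$, because $U$ is nondecreasing.
\end{proof}

\section{Proof of Theorem \ref{thmnorm}}\label{secproof}

Put
$$
\eta=L^{-37},\qquad z_1=z(1),\qquad \mathcal H=\{\x\in\BB:P(F(\x))>X^{1+\eta}\}.
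$$
For large $B$ we have $r\eta\ge(\log\log B)^{-37}$. So it suffices to derive a contradiction, for large $B$, from the assumption
\begin{equation}\label{hyp}
|\mathcal H|\le B^r/(\log B)^\kappa .
\end{equation}

Let $\mathcal M$ be the set of ideals $\p\mathfrak b$ of norm in $(X/2,X]$, where $\p$ is a prime ideal of degree one, and $N\mathfrak b\le z_1$ is squarefree with no prime factor up to $p_0$. Define
$$
R(\x)=\#\{\mathfrak m\in\mathcal M:\ \x\in\Lambda(\mathfrak m)\}.
$$
We bound $\M R$ from below and from above.

\subsection{Lower bound for $\M R$}
Consider the squarefree $b$ composed of primes at most $z_1^{1/3}$, with the weights $\varrho(b)/b$. By \eqref{mertens}, their total weight is $\gg\log z_1$, and the weighted mean of $\log b$ is at most $\frac13\log z_1+O(1)$. So those with $b\le z_1$ carry at least half of the weight. By \eqref{pit},
$$
|\mathcal M|\gg\frac X\LL\sum_{b\le z_1}\frac{\mu^2(b)\varrho(b)}b\gg\frac{X\log z_1}\LL\gg\frac XL .
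$$
For $\mathfrak m\in\mathcal M$, the lattice $\Lambda(\mathfrak m)$ has determinant at most $B^r$. By Minkowski's theorem it meets $\BB$. Hence
\begin{equation}\label{lower}
\M R\gg L^{-1}.
\end{equation}

\subsection{Splitting the support of $R$}
The prime $\p$ in $\p\mathfrak b\in\mathcal M$ has norm at least $X^{1/2}$. So a given $\x$ allows only $O(1)$ choices of $\p$. Once $\p$ is chosen, $N\mathfrak b$ lies in an interval $(t,2t]$. Thus
\begin{equation}\label{RDelta}
R\ll\Delta_{z_1}\quad\text{on }\BB .
\end{equation}

Let $P_1(\x)\ge P_2(\x)\ge\cdots$ be the prime factors of $F(\x)$, repeated according to multiplicity and followed by $1$'s. If $R(\x)>0$, then $F(\x)$ has a divisor $m\in(X/2,X]$, and $|F(\x)|/m\le2c_0X^k$. A prime larger than $2c_0X$ does not divide $m$. Therefore
\begin{equation}\label{Pk}
R(\x)>0\ \Longrightarrow\ P_k(\x)\le2c_0X .
\end{equation}

Choose $\theta_0=2^{-i_0}\eta$, with $i_0$ a positive integer, such that
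$$
\LL^{-1+1/(6r)}\le\theta_0<2\LL^{-1+1/(6r)}.
$$
By \eqref{Pk}, the support of $R$ is covered by $\mathcal H$ and the following sets:
\begin{align*}
\mathcal S&=\{\x\in\BB\setminus\mathcal H:\ P_k(\x)\le X^{1-\eta}\},\\
\mathcal T_\theta&=\{\x\in\BB:\ X^{1-2\theta}<P_k(\x)\le X^{1-\theta}\}\qquad(\theta=2^{-i}\eta,\ 1\le i\le i_0),\\
\mathcal U&=\{\x\in\BB:\ X^{1-\theta_0}<P_k(\x)\le2c_0X\}.
\end{align*}

\begin{lem}\label{lemholder}
Let $\theta_0\le\theta\le\eta$ and $z=z(\theta)$. For every $\mathcal A\subset\BB$,
$$
\M(R\one_{\mathcal A})\ll\bigl(\M(W_z\one_{\mathcal A})\bigr)^{1/3}\bigl(L^{11/4}\theta^{-1/3}\bigr)^{2/3}.
$$
\end{lem}

\begin{proof}
By \eqref{RDelta}, \eqref{split} and H\"older's inequality,
$$
\M(R\one_{\mathcal A})\ll\bigl(\M(W_z\one_{\mathcal A})\bigr)^{1/3}\bigl(\M(W_z\Delta_{z,z_1}^{3/2})\bigr)^{2/3}.
$$
The function $W_z\Delta_{z,z_1}^{3/2}$ is a weight of order $z_1$, so \eqref{ind1} applies to it. Its two factors are independent under $\PP$. We have $\log z_1/\log z=1/\theta$ and $2^{3/2}-\frac52<\frac13$. So Propositions \ref{propmean} and \ref{propmom} show that its expectation is $O(L^{11/4}\theta^{-1/3})$.
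\end{proof}

\subsection{Contribution of $\mathcal H$}
The function $2^q-q-1$ vanishes at $q=1$, where its derivative is $\log4-1<\kappa$. Fix $q\in(1,2]$ with $2^q-q-1<\kappa(q-1)$. By \eqref{ind1}, Proposition \ref{propmom} with $y=e$, and \eqref{hyp}, there is a constant $c_2>0$ such that
\begin{equation}\label{contH}
\M(R\one_{\mathcal H})\ll\M(\Delta_{z_1}\one_{\mathcal H})\le(\M\Delta_{z_1}^q)^{1/q}(\M\one_{\mathcal H})^{1-1/q}\ll\LL^{-c_2}.
\end{equation}
For $e\le z\le z_1$ we have $W_z\le(2+\omega(F))\Delta_{z_1}$. Together with \eqref{manyprimes}, this also gives
\begin{equation}\label{WH}
\M(W_z\one_{\mathcal H})\ll J\LL^{-c_2}+\LL^{-10}\ll\eta .
\end{equation}

\subsection{Contribution of $\mathcal S$}
This is the weighted form of Chebyshev's argument. Let $z=z(\eta)$, $w=W_z$, and
$$
g(\x)=\sum_{z<p\le X^{1-\eta}}v_p(F(\x))\log p .
$$
This is the function of Proposition \ref{propind} with $c(\p^j)=\log N\p$. By Lemma \ref{lemlocal}, the ideals $\p^j$ with $j\ge2$ or $\deg\p\ge2$ contribute $O(1)$ to $\sum c(\q)/i(\q)$. So \eqref{ind2} and \eqref{mertens} give
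\begin{equation}\label{budget}
\M(wg)\le(\LL+O(1))\,\E w .
\end{equation}

Let $\mathcal E$ be the set of $\x\in\BB$ with at least one of the following properties:

\noindent$\bullet$ $|F(\x)|<X^{k+1-\eta}$;

\noindent$\bullet$ $p^{v_p(F(\x))}>z^{2d}$ for some $p\le z$;

\noindent$\bullet$ $\omega(F(\x))>J$.

\noindent By Lemma \ref{lemexc}, the first two properties hold on a set of density $O(X^{-\eta/d}+1/z)$, and $\M w^2\ll\LL^{O(1)}$. The Cauchy--Schwarz inequality and \eqref{manyprimes} yield
\begin{equation}\label{WE}
\M(w\one_{\mathcal E})\ll\LL^{-10}.
\end{equation}

Let $j(\x)$ be the number of prime factors of $F(\x)$ larger than $X^{1-\eta}$, counted with multiplicity. By \eqref{size}, $j(\x)\le k+1$. Suppose that $\x\notin\mathcal E\cup\mathcal H$. The primes up to $z$ contribute at most $2dJ\log z\le\eta\LL$ to $\log|F(\x)|$. Each of the $j(\x)$ large primes contributes at most $(1+\eta)\LL$. Hence
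$$
\frac{g(\x)}\LL\ge k+1-2\eta-(1+\eta)j(\x)\ge k+1-j(\x)-(k+3)\eta .
$$
On $\mathcal S$ we have $j\le k-1$. Let $\mathcal Z$ be the set where $j=k+1$. Then, at every point of $\BB$,
\begin{equation}\label{pointwise}
\one_{\mathcal S}\le\frac g\LL-1+(k+3)\eta+\one_{\mathcal Z}+2\cdot\one_{\mathcal E\cup\mathcal H}.
\end{equation}

If $\x\in\mathcal Z$, the cofactor of the $k+1$ large primes is at most $Y=X^{(k+2)\eta}$. So $\sigma_p(\x)=0$ for $Y<p\le z_1$. Note that $z<Y<z_1$. Apply \eqref{ind1} to the weight $w\prod_{Y<p\le z_1}\one_{\sigma_p=0}$, and then use independence and \eqref{euler}. We get
\begin{equation}\label{WZ}
\M(w\one_{\mathcal Z})\ll\frac{\log Y}{\log z_1}\,\E w\ll\eta L\,\E w .
\end{equation}

Multiply \eqref{pointwise} by $w$ and average over $\BB$. By \eqref{budget} and \eqref{ind1}, the term $g/\LL-1$ contributes at most $O(\E w/\LL)$. The other terms are bounded by \eqref{WH}, \eqref{WE} and \eqref{WZ}. With Proposition \ref{propmean}, we find
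$$
\M(w\one_{\mathcal S})\ll\eta L\,\E w\ll\eta L^{15/4}.
$$
Lemma \ref{lemholder} now gives
\begin{equation}\label{contS}
\M(R\one_{\mathcal S})\ll L^{37/12}\eta^{1/9}.
\end{equation}

\subsection{Contribution of the sets $\mathcal T_\theta$}
Let $z=z(\theta)$. Let $g(\x)$ now be the number of prime ideals that divide $\ell(\x)$ and lie above a prime $p\in(X^{1-2\theta},X^{1-\theta}]$. Then $\one_{\mathcal T_\theta}\le g$. By \eqref{ind2} and Proposition \ref{propmean},
$$
\M(W_z\one_{\mathcal T_\theta})\le\E W_z\sum_{X^{1-2\theta}<p\le X^{1-\theta}}\frac dp+O(\LL^{-9})\ll\theta L^{11/4}.
$$
Lemma \ref{lemholder} gives $\M(R\one_{\mathcal T_\theta})\ll L^{11/4}\theta^{1/9}$. Summing the geometric series, we obtain
\begin{equation}\label{contT}
\sum_\theta\M(R\one_{\mathcal T_\theta})\ll L^{11/4}\eta^{1/9}.
\end{equation}

\subsection{Contribution of $\mathcal U$}
There are $O(X/\LL)$ prime ideals above the primes $p\in(X^{1-\theta_0},2c_0X]$, and each $\ell(\x)$ lies in $O(1)$ of them. By \eqref{lattice} and Lemma \ref{lemerr},
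\begin{equation}\label{densU}
\M\one_{\mathcal U}\ll\theta_0+\LL^{-1/r}\ll\LL^{-1/r}.
\end{equation}
For large $r$ this is too weak to be combined with \eqref{RDelta}. We show instead that $R$ is small on $\mathcal U$. Put $z_0=2c_0X^{k\theta_0}$, so that $z_0\le z_1$. We claim that
\begin{equation}\label{RU}
R(\x)\ll\prod_{p\le z_0}(1+\sigma_p(\x))\qquad(\x\in\mathcal U).
\end{equation}

Fix $\x\in\mathcal U$ and one of the $O(1)$ possible primes $\p$. Let $\p\mathfrak b\in\mathcal M$ divide $\ell(\x)$. It suffices to show that the prime factors of $\mathfrak b$ of norm larger than $z_0$ are determined by $\x$ and $\p$.

\noindent$\bullet$ If $N\p$ is one of $P_1(\x),\dots,P_k(\x)$, then $N\mathfrak b\le X^{\theta_0}\le z_0$. So there are no such factors.

\noindent$\bullet$ Otherwise $m=N(\p\mathfrak b)$ is prime to $P_1(\x)\cdots P_k(\x)$, and so it divides
$$
s=\frac{|F(\x)|}{P_1(\x)\cdots P_k(\x)}\le c_0X^{1+k\theta_0}.
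$$
Then $s/m\le z_0$. Consequently every prime $p\in(z_0,z_1]$ which divides $F(\x)$ divides $N\mathfrak b$, and it divides $F(\x)$ exactly once. The factors in question are therefore all the prime ideals that divide $\ell(\x)$ and lie above such a $p$.

This proves \eqref{RU}. By \eqref{ind1} and \eqref{euler}, the square of the right side of \eqref{RU} has mean $\ll(\log z_0)^3\ll\LL^{1/(2r)}$. The Cauchy--Schwarz inequality and \eqref{densU} give
\begin{equation}\label{contU}
\M(R\one_{\mathcal U})\ll\LL^{-1/(4r)}.
\end{equation}

\subsection{End of the proof}
Adding \eqref{contH}, \eqref{contS}, \eqref{contT} and \eqref{contU}, we obtain
$$
\M R\ll L^{37/12}\eta^{1/9}=L^{-37/36}.
$$
For large $B$ this contradicts \eqref{lower}. So \eqref{hyp} is false, and Theorem \ref{thmnorm} is proved.

\section{Proof of Theorem \ref{thmbin} and of Corollary \ref{corcyc}}\label{secend}

Let $F$ be as in Theorem \ref{thmbin}. Put $a=F(1,0)\ne0$, and let $\vartheta$ be a root of $F(t,1)$. Take $K=\Q(\vartheta)$, $\alpha_1=a$ and $\alpha_2=-a\vartheta$. These are linearly independent algebraic integers, and
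$$
N_{K/\Q}(\alpha_1x+\alpha_2y)=a^{d-1}F(x,y).
$$
Theorem \ref{thmnorm} applies with $r=2$ and $k=d/2-1$. For large $B$, the primes that it produces do not divide $a$. This proves Theorem \ref{thmbin}.

Now take $F=\Phi_n$. For each large $B$ we obtain a nonzero pair $(x,y)$ with $|x|,|y|\le B$, and a prime $p\mid\Phi_n(x,y)$ with $p>B^{2+1/(\log\log B)^{37}}$. If $p$ divided one of $x$ and $y$, it would divide both, which is impossible since $p>B$. So $x/y$ is a root of $\Phi_n(t,1)$ in $\F_p^\times$. It has order $n$ because $p\nmid n$.

Put $\delta=(\log\log p)^{-37}$. Then $\delta\le(\log\log B)^{-37}\le\frac12$, and so
$$
B<p^{1/(2+\delta)}\le p^{1/2-\delta/5}.
$$
Letting $B$ tend to infinity proves Corollary \ref{corcyc}.

\end{document}
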